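\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\zo}{\{0,1\}}
\newcommand{\e}{\epsilon}
\newcommand{\E}{\mathop{{}\mathbb{E}}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Raz}{\mathrm{Raz}}
\newcommand{\nm}{\mathrm{nm}}

\title{Resilient selection: Two-source extractors with\\ negligible error and square-root entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A two-source extractor maps two independent $n$-bit strings, of min-entropy $k_1$ and $k_2$, to a string that is $\e$-close to uniform. We construct such extractors, computable in time $\mathrm{poly}(n)$, whenever $k_1k_2\ge n\log^C(n/\e)$ for an absolute constant $C$. Thus entropy $\sqrt n\,\mathrm{polylog}(n)$ suffices for negligible error, and entropy $n^{1/2+\gamma}$ suffices for error $2^{-n^{\Omega(\gamma)}}$. The published constructions known to us either have inverse-polynomial error or need a source of linear entropy.

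The inverse-polynomial error comes from the influence of bad players on a resilient function, which the KKL theorem makes unavoidable. We use a resilient function only to select a seed. We then show, using the approximate degree of AND, that the bad players cannot turn their influence on the seed into bias of the output.
\end{abstract}

\section{Introduction}

A resilient function combines the bits of many players into an output that a small coalition is unlikely to control. These functions originate in \emph{coin flipping} \cite{BL85,AL93}. They are also the last step in the \emph{two-source extractors} of Chattopadhyay and Zuckerman \cite{CZ19} and Meka \cite{Mek17}, where the bias of the function and the influence of the coalition become the error of the extractor.

Ivanov and Viola \cite{IV24} give explicit depth-3 circuits on $n$ bits with bias $n^{-1+o(1)}$, on which $q$ players have influence $O(q\log^2n/n)$. By the KKL theorem \cite{KKL88}, a balanced function always has a single player of influence $\Omega(\log n/n)$. So no further optimization of resilient functions can bring the error of these extractors below inverse polynomial. Reaching \emph{negligible} error $n^{-\omega(1)}$, as cryptographic applications require, is a central open problem of the area \cite{CZ19,BCDLT18}. We reach it for entropy about $\sqrt n$.

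\begin{defn}
An \emph{$(n,k)$-source} is a random variable on $\zo^n$ that takes each value with probability at most $2^{-k}$. A map $F:\zo^n\times\zo^n\to\zo^m$ is a \emph{$(k_1,k_2,\e)$-extractor} if $F(X,Y)$ is within statistical distance $\e$ of uniform for every $(n,k_1)$-source $X$ and every independent $(n,k_2)$-source $Y$.
\end{defn}

Logarithms are in base 2, and \emph{explicit} means computable in time $\mathrm{poly}(n)$. The letter $c$ stands for a positive absolute constant whose value can change from one use to the next. It never depends on the constant $C$ below, which is chosen last.

\begin{thm}\label{thm:main}
There is a constant $C$ such that the following holds for all large enough $n$, all $\e\in(0,1/2]$, and all integers $1\le k_1\le k_2\le n$. If
\[
k_1k_2\ \ge\ n\log^C(n/\e),
\]
then there is an explicit $(k_1,k_2,\e)$-extractor with at least $k_1/500$ output bits.
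\end{thm}

The exponent of the running time does not depend on $\e$. A standard transformation then lengthens the output.

\begin{cor}\label{cor:long}
With a larger $C$, Theorem \ref{thm:main} holds with $\lfloor k_2/2\rfloor$ output bits.
\end{cor}

We now review earlier constructions. Chor and Goldreich \cite{CG88} showed that inner product has exponentially small error at entropy rate above $1/2$. Raz \cite{Raz05} needs this rate from only one of the sources. Bourgain \cite{Bou05} went slightly below rate $1/2$ in both, and Lewko \cite{Lew19} approached $4/9$.

A second line of work, starting with \cite{CZ19}, handles far smaller entropy, down to $c\log n$ \cite{Li23}. Its running time is at least polynomial in $1/\e$. For negligible error at such entropies there is a reduction to non-malleable extractors with parameters not achieved by known explicit constructions \cite{BCDLT18}. There is also a \emph{condenser} \cite{BCDT19}, whose output has high entropy but need not be close to uniform. In the table, $\gamma>0$ is a small constant.

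\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
$k_1$ & $k_2$ & Error & Citation\\ \hline
$(1/2+\gamma)n$ & $(1/2+\gamma)n$ & $2^{-\Omega(n)}$ & \cite{CG88}\\ \hline
$\ge c\log n$ & $(1/2+\gamma)n$ & $2^{-\Omega(k_1)}$ & \cite{Raz05}\\ \hline
$(1/2-c)n$ & $(1/2-c)n$ & $2^{-\Omega(n)}$ & \cite{Bou05}\\ \hline
$(4/9+\gamma)n$ & $(4/9+\gamma)n$ & $2^{-\Omega(n)}$ & \cite{Lew19}\\ \hline
$\log^cn$ & $\log^cn$ & $n^{-c}$ & \cite{CZ19,Mek17}\\ \hline
$c\log n$ & $c\log n$ & constant & \cite{Li23}\\ \hline
$\sqrt n\log^cn$ & $\sqrt n\log^cn$ & $n^{-\log n}$ & Theorem \ref{thm:main}\\ \hline
$n^{1/2+\gamma}$ & $n^{1/2+\gamma}$ & $2^{-n^{c\gamma}}$ & Theorem \ref{thm:main}\\ \hline
$\log^cn$ & $n/\log n$ & $n^{-\log n}$ & Theorem \ref{thm:main}\\ \hline
\end{tabular}
\end{center}

Theorem \ref{thm:main} does not reach polylogarithmic entropy in both sources. See Section \ref{sec:future}.

\subsection{Proof of Theorem \ref{thm:main}}

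The extractor has two stages. First, a resilient circuit selects a short string $r=R(x,y)$ of high entropy. Second, $r$ is used as a seed to hash $y$ to a string of entropy rate close to 1, which is fed together with $x$ to Raz's extractor.

The difficulty is that $r$ depends on $x$ and $y$. Bad players do influence $r$, and they might steer it toward seeds that give a preferred output. However, in our circuit they act only through ANDs of about $n$ bits, each of which depends on $y$ through a short string. AND is approximated by a polynomial of degree about $\sqrt n$. Hence the event $R=r$ is approximated by a combination of functions that each see only a small part of the entropy of $y$. The second stage has exponentially small correlation with every such function.

Several ingredients are borrowed. Generating almost independent players from a non-malleable extractor and a sampler is due to \cite{CZ19}, and XORing players so that one good player suffices appears in \cite{BDT17}. The selection is in the spirit of \cite{AL93,RZ01}, and as in \cite{IV24} we analyze a circuit on biased bits with samplers and the Bonferroni inequalities. Getting entropy with negligible error from resilient functions goes back to \cite{BCDT19}. The approximation of AND is from \cite{NS94}, and its tradeoff between degree and weight is studied in \cite{BW17,HV22}. It is the polynomial counterpart of the quantum protocol for disjointness \cite{BCW98}. Tal \cite{Tal17} used approximate degree in a related way to bound correlation with inner product. The new step is to design the selection so that this approximation decouples it from the second stage.

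\paragraph*{Parameters}
Put
\[
h:=\lceil\log(n/\e)\rceil,\qquad s:=h^3,\qquad \delta:=2^{-h^5}.
\]
Then $h\ge\log n$ and $2^{-h}\le\e/n$. After adjusting $C$ we may assume $k_1k_2\ge nh^C$. In particular $h^C\le k_1\le k_2\le n$.

We use strong seeded extractors in the following form. Surplus seed bits are simply ignored.

\begin{thm}[\cite{GUV09}]\label{thm:guv}
There is a positive integer $c_0$ such that for all $n$, all $\alpha\in(0,1/2]$, and all integers $d,k\ge c_0\log(n/\alpha)$ with $k\le n$, there is an explicit $\Ext:\zo^n\times\zo^d\to\zo^{\lfloor k/2\rfloor}$ with this property. For every $(n,k)$-source $Y$, the distance of $\Ext(Y,r)$ from uniform is at most $\alpha$ on average over $r\in\zo^d$.
\end{thm}

Let $\beta:=1/(4c_0)$, and let $u$ be the power of two in $[n^{2c_0},2n^{2c_0})$. Note that
\begin{equation}\label{eq:u}
\sqrt n\le u^\beta\le2\sqrt n .
\end{equation}

\paragraph*{Constructing a circuit through two samplers}
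The players are outputs of a non-malleable extractor.

\begin{thm}[\cite{CGL16}]\label{thm:nm}
Let $k_0=\lceil(t\log(n/\eta))^c\rceil\le n$, for a suitable constant $c$. There is an explicit $\nm:\zo^n\times\zo^{d_0}\to\zo$ with $d_0\le k_0$ and this property. Let $X$ be an $(n,k_0)$-source, $W$ an independent uniform seed, and $f_1,\dots,f_t$ maps on $\zo^{d_0}$ without fixed points. Then replacing the first entry of
\[
\big(\nm(X,W),\ \nm(X,f_1(W)),\dots,\nm(X,f_t(W)),\ W\big)
\]
by an independent uniform bit changes the distribution by at most $\eta$.
\end{thm}

We take $t:=h^8$ and $\eta:=2^{-2h^8}$, so $d_0\le k_0\le h^c<k_1$. We check in Section \ref{sec:resilience} that $d_0\ge h^8$. We write a seed as a \emph{sample} of $d:=d_0-h^2$ bits followed by a \emph{label} of $h^2$ bits. The samples are computed from $y$ by two samplers. One has small error, and the other has nearly linear length.

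\begin{lem}\label{lem:samplers}
There are explicit $G:\zo^n\times[u]\to\zo^d$ and $G':\zo^n\times[v]\to\zo^d$, where $n\le v\le nh^c$, such that for every $Q\subseteq\zo^d$ of density at most $1/n$, all but at most $2^{2d+1}$ strings $y$ satisfy
\[
|\{a:G(y,a)\in Q\}|\le 2u/n\quad\text{and}\quad|\{j:G'(y,j)\in Q\}|\le\beta v .
\]
\end{lem}

In particular $v\le n^2$. Let $b:=\lceil\log(4v)\rceil\le3h$. Let $\theta$ be the largest multiple of $2^{-b}$ in $[0,1]$ for which $p:=(1-\theta)^v$ is at least $4h/u$.

\begin{fact}\label{fact:p}
We have $4h/u\le p\le8h/u$ and $\theta v\le\ln u$.
\end{fact}

\begin{defn}
A \emph{cell} is a triple $z=(\ell,a,j)\in[h]\times[u]\times[v]$. Fix distinct labels $\langle e,z,i\rangle\in\zo^{h^2}$ for $e\in\zo$, cells $z$, and $i\in[b]$. On input $(x,y)$, the \emph{value} of $z$ is the $b$-bit integer whose $i$th bit is
\[
\nm\big(x,\ G(y,a)\circ\langle0,z,i\rangle\big)\ \oplus\ \nm\big(x,\ G'(y,j)\circ\langle1,z,i\rangle\big).
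\]
The cell \emph{fires} if its value is less than $\theta2^b$.

A \emph{candidate} is a pair $(\ell,a)\in[h]\times[u]$. It is \emph{alive} if none of its $v$ cells fires. For a set $A$ of candidates, $Z_A(x,y)\in\zo$ indicates that all of them are alive.

Finally, $R(x,y):=(r_1,\dots,r_h)\in[u]^h$, where $r_\ell$ is the least $a$ such that $(\ell,a)$ is alive. If for some $\ell$ there is no such $a$, then $R(x,y):=\bot$.
\end{defn}

The two samplers play different roles. Thanks to $G'$, no candidate can be kept alive by bad players. Thanks to $G$, most candidates have no bad players at all.

\paragraph*{The final construction}
We state Raz's extractor for the parameters we need (his Theorem 1 with $\delta=1/4$).

\begin{thm}[\cite{Raz05}]\label{thm:raz}
Let $n$ be large, $\log^2n\le k\le n_1\le n$, and $m=\lfloor k/200\rfloor$. There is an explicit $\Raz:\zo^{n_1}\times\zo^n\to\zo^m$ whose output is $2^{-m}$-close to uniform on every $(n_1,0.8n_1)$-source and every independent $(n,k)$-source.
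\end{thm}

We use it with $n_1:=\lfloor k_2/2\rfloor$ and $k:=\lfloor k_1/2\rfloor$. Thus $k_1/500\le m\le n_1/200$. Let $\Ext:\zo^n\times[u]^h\to\zo^{n_1}$ be given by Theorem \ref{thm:guv} for entropy $k_2$, seed length $h\log u$, and error $\alpha:=nu^{-4\beta h}$. This is allowed, since $c_0\log(n/\alpha)=h\log u\le k_2$. Define
\[
F_r(x,y):=\Raz\big(\Ext(y,r),\,x\big),\qquad F(x,y):=F_{R(x,y)}(x,y),
\]
with $F(x,y):=0^m$ if $R(x,y)=\bot$. There are $huv=\mathrm{poly}(n)$ cells, so $F$ is explicit.

\paragraph*{The resilience property}
For most $y$, the selection succeeds, has high entropy, and involves few alive candidates.

\begin{lem}\label{lem:select}
Fix an $(n,k_1)$-source $X$. All but at most $2^{2d+1}$ strings $y$, which we call \emph{typical}, satisfy:
\begin{enumerate}
\item $\P[R(X,y)=\bot]\le2^{-h}$.
\item $\P[R(X,y)=r]\le2u^{-h+2\beta h}$ for every $r\in[u]^h$.
\item $\sum_{B}\E[Z_B(X,y)]\le2^{1-s}$, where $B$ ranges over the sets of exactly $s$ candidates.
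\end{enumerate}
\end{lem}

To use the last item we need the Bonferroni inequalities.

\begin{fact}\label{fact:bonf}
For $z_1,\dots,z_N\in\zo$ and $K\ge1$, writing $z_I:=\prod_{i\in I}z_i$,
\[
\Big|\prod_{i\in[N]}(1-z_i)-\sum_{|I|<K}(-1)^{|I|}z_I\Big|\le\sum_{|I|=K}z_I .
\]
Suppose moreover that the $z_i$ are random, that $\pi\in[0,1]$ and $K\ge2eN\pi$, and that $|\E[z_I]-\pi^{|I|}|\le\xi$ whenever $|I|\le K$. Then
\[
\big|\P[z_1=\dots=z_N=0]-(1-\pi)^N\big|\le2^{1-K}+(N+1)^K\xi .
\]
\end{fact}

\paragraph*{The approximation property}
\begin{defn}
A function $\phi:\zo^n\times\zo^n\to\zo$ is \emph{simple} if $\phi(x,y)=\phi'(x,\tau(y))$ for some $\phi'$ and some $\tau$ that takes at most $2^{n_1/20}$ values.
\end{defn}

The next lemma is the only place where the product $k_1k_2$ matters. It holds at every input, with no assumption on which players are bad.

\begin{lem}\label{lem:approx}
For every set $A$ of at most $2s$ candidates, there are simple functions $\phi_i$ and reals $\lambda_i$ such that $\sum_i|\lambda_i|\le2^{m/2}$ and $|Z_A-\sum_i\lambda_i\phi_i|\le\delta$ everywhere.
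\end{lem}

\paragraph*{Proving small error}
Fix independent sources $X,Y$ of min-entropy $k_1,k_2$. Fix a test $T\subseteq\zo^m$, and let $\psi:=\one_T-|T|/2^m$, so $|\psi|\le1$. Call $y$ \emph{light for $r$} if
\[
\P[\Ext(Y,r)=\Ext(y,r)]\le2^{1-n_1}.
\]

\begin{lem}\label{lem:corr}
We have $\sum_{r\in[u]^h}\P[Y\text{ is not light for }r]\le2\alpha u^h$. Moreover, for every $r$, every set $\Lambda$ of strings that are light for $r$, and every simple $\phi$,
\[
\big|\E[\one_\Lambda(Y)\,\phi(X,Y)\,\psi(F_r(X,Y))]\big|\le2^{1-m}.
\]
\end{lem}

These lemmas imply the theorem.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We must show $|\E[\psi(F(X,Y))]|\le\e$. Let $\Lambda_r$ be the set of typical strings that are light for $r$. We first discard three events.
\begin{itemize}
\item $Y$ is not typical. This has probability at most $2^{2d+1-k_2}\le2^{-h}$.
\item $Y$ is typical and $R=\bot$. This has probability at most $2^{-h}$, by Lemma \ref{lem:select}(1).
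\item $Y$ is typical, $R\neq\bot$, and $Y$ is not light for $R$. By Lemma \ref{lem:select}(2), Lemma \ref{lem:corr} and \eqref{eq:u}, this has probability at most
\[
2\alpha u^h\cdot2u^{-h+2\beta h}=4nu^{-2\beta h}\le4n^{1-h}\le2^{-h}.
\]
\end{itemize}
Therefore $|\E[\psi(F)]|\le3\cdot2^{-h}+|\Sigma|$, where
\[
\Sigma:=\sum_{r\in[u]^h}\E\big[\one_{\Lambda_r}(Y)\,\one_{R=r}\,\psi(F_r)\big].
\]

Let $A_r:=\{(\ell,r_\ell):\ell\in[h]\}$ and $P_r:=\{(\ell,a):a<r_\ell\}$. Then $R=r$ exactly when all of $A_r$ is alive and none of $P_r$ is. By Fact \ref{fact:bonf},
\[
\Big|\one_{R=r}-\sum_{B\subseteq P_r,\ |B|<s}(-1)^{|B|}Z_{A_r\cup B}\Big|\le\sum_{|B|=s}Z_B .
\]
Every string in $\Lambda_r$ is typical, so Lemma \ref{lem:select}(3) gives
\[
|\Sigma|\le u^h2^{1-s}+\sum_{r}\ \sum_{B\subseteq P_r,\ |B|<s}\big|\E[\one_{\Lambda_r}(Y)\,Z_{A_r\cup B}\,\psi(F_r)]\big| .
\]
The double sum has at most $u^h(hu+1)^s\le2^{ch^4}$ terms, and $|A_r\cup B|\le2s$ in each. By Lemmas \ref{lem:approx} and \ref{lem:corr}, each term is at most $\delta+2^{m/2}\cdot2^{1-m}$. Since $m\ge h^C/500$,
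\[
|\Sigma|\le2^{ch^2-h^3}+2^{ch^4}\big(2^{-h^5}+2^{1-m/2}\big)\le2^{-h}.
\]
The error is thus at most $4\cdot2^{-h}\le\e$.
\end{proof}

\subsection{Future directions}\label{sec:future}

The main remaining problem is to obtain negligible error when $k_1k_2$ is much smaller than $n$. The first stage already works at entropy $\log^c(n/\e)$. The loss comes from Lemma \ref{lem:approx}, and the approximate degree of AND on $v$ bits really is $\Omega(\sqrt v)$ \cite{NS94}. The complement of $Z_A$ is a union of rectangles, so one route is to prove better correlation bounds against such unions. That question is close to the open problem of lower bounds for Arthur--Merlin communication \cite{GPW18}.

A second problem is the dependence on $\e$. Even for sources of linear entropy, our error is $2^{-n^{c}}$ rather than $2^{-\Omega(n)}$.

\subsection{Organization}

Lemmas \ref{lem:samplers}, \ref{lem:select}, \ref{lem:approx} and \ref{lem:corr} are proved in Sections \ref{sec:samplers}, \ref{sec:resilience}, \ref{sec:approx} and \ref{sec:corr}, in that order. Section \ref{sec:deferred} contains the proofs of the two facts and of Corollary \ref{cor:long}.

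\section{Explicit samplers}\label{sec:samplers}

Here we prove Lemma \ref{lem:samplers}. Both samplers come from seeded extractors by the usual argument. To keep the length of $G'$ nearly linear, we first compress $y$ with the expander of \cite[Theorem 3.3]{GUV09}, taking their powering parameter equal to 2.

\begin{thm}[\cite{GUV09}]\label{thm:pv}
Let $q$ be a power of two and $k\ge1$. There is a map $\Gamma:\zo^n\times[q]\to\zo^{(k+1)\log q}$, computable in time $\mathrm{poly}(n,k,\log q)$, such that $|\Gamma(S\times[q])|\ge(q-nk)|S|$ for every $S$ of size at most $2^k$.
\end{thm}

\begin{proof}[Proof of Lemma \ref{lem:samplers}]
Put $k:=2d$, and fix $Q$ of density at most $1/n$.

Let $G$ be the extractor of Theorem \ref{thm:guv} for entropy $k$, error $1/n$, and seed length $\log u\ge c_0\log(n^2)$. Suppose that $2^k$ strings $y$ each had more than $2u/n$ indices $a$ with $G(y,a)\in Q$. The uniform distribution on these strings, with a uniform $a$, would hit $Q$ with probability more than $2/n$. This contradicts Theorem \ref{thm:guv}.

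For $G'$, let $q$ be the power of two in $[4nk/\beta,8nk/\beta)$, and let $n':=(k+1)\log q\le h^c$. Let $\Ext':\zo^{n'}\times\zo^{d'}\to\zo^d$ be the extractor of Theorem \ref{thm:guv} for entropy $k$ and error $\beta/4$, with $d':=\lceil c_0\log(4n'/\beta)\rceil$. Define
\[
G'(y,(i,i')):=\Ext'(\Gamma(y,i),i').
\]
The number of indices is $v=q2^{d'}$, which lies in $[n,nh^c]$.

Suppose that a set $S$ of $2^k$ strings each had more than $\beta v$ indices with $G'(y,j)\in Q$. By Theorem \ref{thm:pv}, the map $\Gamma$ can be made injective on $S\times[q]$ by changing at most a fraction $nk/q\le\beta/4$ of its values. So on a uniform element of $S\times[q]$, its output is $\beta/4$-close to an $(n',k)$-source. Then $G'$ hits $Q$ with probability at most $\beta/4+\beta/4+1/n<\beta$, a contradiction.

Each sampler therefore has fewer than $2^{2d}$ exceptional strings.
\end{proof}

\section{Samplers to resilience}\label{sec:resilience}

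Here we prove Lemma \ref{lem:select}. We first show that, for typical $y$, most cells behave independently. We then pass from cells to candidates, and from candidates to $R$.

\subsection{Good cells}

Fix an $(n,k_0)$-source $X$ and write $N_w:=\nm(X,w)$. Call a seed $w$ \emph{bad} if there are seeds $w_1,\dots,w_t\neq w$, not necessarily distinct, such that replacing $N_w$ in $(N_w,N_{w_1},\dots,N_{w_t})$ by an independent uniform bit changes the distribution by more than $\sqrt\eta$. Otherwise $w$ is \emph{good}.

At most a $\sqrt\eta$ fraction of the seeds are bad, by the argument of \cite{CZ19}. Indeed, set $f_i(w):=w_i$ for bad $w$, and let $f_i(w)$ be any other seed for good $w$. The distance in Theorem \ref{thm:nm} is at least $\sqrt\eta$ times the fraction of bad seeds, and it is at most $\eta$.

This also gives the promised bound on $d_0$. For any seed $w$, the bit $\nm(\cdot,w)$ is constant on some $(n,n-1)$-source, and $w$ is bad for that source. Hence $2^{-d_0}\le\sqrt\eta$, that is, $d_0\ge h^8$.

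Now fix the $(n,k_1)$-source $X$ of Lemma \ref{lem:select}. Let $Q\subseteq\zo^d$ be the set of samples that form a bad seed with some label. Its density is at most $2^{h^2}\sqrt\eta\le1/n$. Call $y$ \emph{typical} if it satisfies the conclusion of Lemma \ref{lem:samplers} for this $Q$, and fix a typical $y$. All probabilities in this section are over $X$.

Call $a\in[u]$ \emph{clean} if $G(y,a)\notin Q$. Call a cell $(\ell,a,j)$ \emph{good} if $a$ is clean or $G'(y,j)\notin Q$. The number $g_a$ of good cells of a candidate $(\ell,a)$ does not depend on $\ell$. We have $g_a=v$ for clean $a$, and $g_a\ge(1-\beta)v$ for every $a$. At most $2u/n$ indices $a$ are not clean.

\begin{prop}\label{prop:cells}
For every set $I$ of at most $h^6$ good cells, the probability that all of them fire is within $t\sqrt\eta$ of $\theta^{|I|}$.
\end{prop}

\begin{proof}
The values of these cells consist of $b|I|$ bits, each of the form $N_w\oplus N_{w'}$ with $w$ good. The $2b|I|\le t$ seeds involved are distinct, because their labels are. Go through the $b|I|$ designated good seeds $w$ one at a time, and replace $N_w$ by an independent uniform bit. Each step changes the joint distribution by at most $\sqrt\eta$, since the other entries are either outputs on different seeds or fresh uniform bits. At the end the values of the cells are independent and uniform, and each fires with probability exactly $\theta$.
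\end{proof}

\subsection{Alive candidates}

Put $p_a:=(1-\theta)^{g_a}$. Thus $p_a=p$ for clean $a$, and $p_a\le p^{1-\beta}$ for every $a$.

\begin{prop}\label{prop:cand}
For every set $A$ of at most $2s$ candidates,
\[
\E[Z_A]\le\prod_{(\ell,a)\in A}p_a+\delta .
\]
If $a$ is clean for all $(\ell,a)\in A$, then $|\E[Z_A]-p^{|A|}|\le\delta$.
\end{prop}

\begin{proof}
Let $N\le2sv$ be the number of good cells of the candidates in $A$. By Fact \ref{fact:p}, $N\theta\le2s\ln u\le ch^4$. So we can apply Fact \ref{fact:bonf} to the firing indicators of these cells, with $K=h^6$, $\pi=\theta$ and, by Proposition \ref{prop:cells}, $\xi=t\sqrt\eta$. The probability that none of them fires differs from $(1-\theta)^N=\prod_{(\ell,a)\in A}p_a$ by at most
\[
2^{1-h^6}+(N+1)^{h^6}\,t\sqrt\eta\ \le\ 2^{1-h^6}+2^{ch^7-h^8}\ \le\ \delta .
\]
If $Z_A=1$ then no good cell fires. The converse holds when all the cells are good.
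\end{proof}

\subsection{Proof of Lemma \ref{lem:select}}

For item 1, fix $\ell$ and consider the candidates $(\ell,a)$ with $a$ clean. Their number is between $u/2$ and $u$, and $s\ge2e\cdot up$ by Fact \ref{fact:p}. Apply Fact \ref{fact:bonf} to their alive indicators, with $K=s$, $\pi=p$ and, by Proposition \ref{prop:cand}, $\xi=\delta$. None of them is alive with probability at most
\[
(1-p)^{u/2}+2^{1-s}+(u+1)^s\delta\ \le\ e^{-2h}+2^{2-s}.
\]
The sum of this bound over $\ell\in[h]$ is at most $2^{-h}$.

For item 2, if $R=r$ then the $h$ candidates $(\ell,r_\ell)$ are alive. By Proposition \ref{prop:cand} this has probability at most $p^{(1-\beta)h}+\delta$. Using $8h\le\sqrt n$ and \eqref{eq:u},
\[
p^{1-\beta}\le8h\cdot u^{-1+\beta}\le u^{-1+2\beta}.
\]
Since also $\delta\le u^{-h}$, the item follows.

For item 3, note that $p^{-\beta}\le u^\beta\le2\sqrt n$. Hence
\[
\sum_{a\in[u]}p_a\le up+\frac{2u}{n}\,p^{1-\beta}\le up\Big(1+\frac4{\sqrt n}\Big)\le16h .
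\]
The sum of $p_a$ over all candidates $(\ell,a)$ is therefore at most $16h^2$. By Proposition \ref{prop:cand},
\[
\sum_{|B|=s}\E[Z_B]\le\frac{(16h^2)^s}{s!}+(hu)^s\delta\le\Big(\frac{16eh^2}{s}\Big)^s+2^{ch^4-h^5}\le2^{1-s}.
\]
This completes the proof. \hfill$\qed$

\section{Approximate degree to simple functions}\label{sec:approx}

Here we prove Lemma \ref{lem:approx}. We split the cells into groups, compute the AND within each group exactly, and approximate the AND of the groups. More groups means that each monomial reads less of $y$, but also that the coefficients are larger. The first cost is paid by $k_2$ and the second by $k_1$.

\begin{prop}\label{prop:cheb}
Let $\rho\ge2$ and $J\ge1$ be integers, $g:=\rho^2$, and $\Delta:=\rho J$. There is a multilinear polynomial $P$ of degree at most $\Delta$ such that $|P(e)-e_1\cdots e_g|\le2^{1-J}$ for all $e\in\zo^g$. The absolute values of its coefficients sum to at most $(1+2g)^\Delta$.
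\end{prop}

\begin{proof}
Let $T_\Delta$ be the Chebyshev polynomial of degree $\Delta$. Let $P$ be the multilinearization of
\[
T_\Delta\Big(\frac{e_1+\dots+e_g}{g-1}\Big)\Big/\ T_\Delta\Big(\frac g{g-1}\Big).
\]
Then $P(1,\dots,1)=1$. At every other point of $\zo^g$ the numerator is at most 1 in absolute value. From $T_\Delta(1+\mu)\ge\frac12(1+\sqrt{2\mu})^\Delta$ for $\mu\ge0$, the denominator is at least $\frac12(1+1/\rho)^{\rho J}\ge2^{J-1}$. This proves the approximation, and shows that $|P|\le1$ on $\zo^g$.

By M\"obius inversion, the coefficient of a monomial of degree $i$ is a signed sum of $2^i$ values of $P$. So the total is at most $\sum_{i\le\Delta}\binom gi2^i\le(1+2g)^\Delta$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:approx}]
Apply Proposition \ref{prop:cheb} with
\[
J:=h^5+1,\qquad\rho:=\Big\lfloor\frac{k_1}{dh^7}\Big\rfloor .
\]
Here $\rho\ge2$ because $k_1\ge h^C$ and $d\le h^c$. Partition $[v]$ into $g=\rho^2$ sets $V_1,\dots,V_g$, possibly empty, of size at most $v/g+1$. Let $e_i(x,y)$ indicate that no cell $(\ell,a,j)$ with $(\ell,a)\in A$ and $j\in V_i$ fires. Then $Z_A=e_1\cdots e_g$, so $P(e_1,\dots,e_g)$ is within $2^{1-J}=\delta$ of $Z_A$ everywhere. We take the $\phi_i$ to be the monomials of $P$, and the $\lambda_i$ to be their coefficients.

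Since $g\le n^2$, the logarithm of $\sum_i|\lambda_i|$ is at most
\[
\rho J\log(1+2n^2)\le6\rho h^6\le6k_1/h\le m/2 .
\]

It remains to see that each monomial is simple. It is $\zo$-valued. It depends on $y$ only through the samples $G(y,a)$ for $(\ell,a)\in A$, and the samples $G'(y,j)$ for $j$ in at most $\Delta$ of the sets $V_i$. The total length of these samples is at most
\[
d\Big(2s+\rho J\Big(\frac v{\rho^2}+1\Big)\Big)=2sd+d\rho J+\frac{dJv}{\rho}\ \le\ h^c+\frac{2k_1}{h^2}+\frac{nh^c}{k_1}.
\]
We have $k_2\ge h^C$, $k_2\ge k_1$ and $k_2\ge nh^C/k_1$. So for large enough $C$ the right side is at most $4k_2/h^2\le n_1/20$.
\end{proof}

\section{Simple functions to small error}\label{sec:corr}

Here we prove Lemma \ref{lem:corr}. The error $\alpha$ of $\Ext$ is much larger than $2^{-m}$, which is why the strings that are not light are removed before any approximation is made.

\begin{proof}[Proof of Lemma \ref{lem:corr}]
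Let $\mu_r$ be the probability that $Y$ is not light for $r$. Equivalently, $\mu_r$ is the total mass of the values of $\Ext(Y,r)$ whose probability exceeds twice the uniform one. So $\Ext(Y,r)$ is at distance at least $\mu_r/2$ from uniform. Theorem \ref{thm:guv} now gives $\sum_r\mu_r\le2\alpha u^h$.

For the second claim, write $\phi(x,y)=\phi'(x,\tau(y))$. For each value $\sigma$ of $\tau$, let
\[
\Lambda^\sigma:=\{y\in\Lambda:\tau(y)=\sigma\},\qquad S^\sigma:=\{x:\phi'(x,\sigma)=1\}.
\]
The expectation we must bound equals
\[
\sum_\sigma\E\big[\one_{\Lambda^\sigma}(Y)\,\one_{S^\sigma}(X)\,\psi(F_r(X,Y))\big].
\]
The terms with $\P[Y\in\Lambda^\sigma]\le2^{-n_1/10}$ contribute at most $2^{n_1/20-n_1/10}\le2^{-m}$ in total.

We claim that every other term is at most $2^{-m}\,\P[Y\in\Lambda^\sigma]$ in absolute value, which finishes the proof. This is clear if $\P[X\in S^\sigma]\le2^{-k_1/2}$, since $m\le k_1/2$. Otherwise, condition on $X\in S^\sigma$ and $Y\in\Lambda^\sigma$. The two sources remain independent, and $X$ has min-entropy at least $k_1/2$. All strings in $\Lambda^\sigma$ are light for $r$, so $\Ext(Y,r)$ takes each value with conditional probability at most
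\[
2^{1-n_1}\cdot2^{n_1/10}\le2^{-0.8n_1}.
\]
By Theorem \ref{thm:raz}, the conditional expectation of $\psi(F_r)$ is at most $2^{-m}$ in absolute value.
\end{proof}

\section{Deferred proofs}\label{sec:deferred}

\subsection{Proof of Fact \ref{fact:p}}

The lower bound on $p$ holds by definition. It gives $e^{-\theta v}\ge p\ge1/u$, so $\theta v\le\ln u$. In particular $\theta\le1/2$, as $v\ge n$. By the maximality of $\theta$,
\[
\frac{4h}u>(1-\theta-2^{-b})^v=p\Big(1-\frac{2^{-b}}{1-\theta}\Big)^v\ge p\,(1-2v2^{-b})\ge\frac p2 .
\]

\subsection{Proof of Fact \ref{fact:bonf}}

Let $z:=\sum_iz_i$. The truncated sum is $\sum_{i<K}(-1)^i\binom zi$. It equals 1 if $z=0$, and $(-1)^{K-1}\binom{z-1}{K-1}$ if $z\ge1$. The first claim follows from $\binom{z-1}{K-1}\le\binom zK$.

For the second claim, take expectations in the first claim twice: for the given $z_i$, and for independent bits of mean $\pi$. The two probabilities differ by at most
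\[
2\binom NK\pi^K+\xi\sum_{i\le K}\binom Ni\ \le\ 2\Big(\frac{eN\pi}K\Big)^K+(N+1)^K\xi\ \le\ 2^{1-K}+(N+1)^K\xi .
\]

\subsection{Proof of Corollary \ref{cor:long}}

Let $D:=\lceil c_0\log(4n/\e)\rceil\le ch$, $\e':=\e2^{-D}/4$, and $k':=\lfloor k_2/2\rfloor$. Since $\log(n/\e')\le ch$, for a larger $C$ Theorem \ref{thm:main} gives an explicit $(k_1,k',\e')$-extractor, after swapping the inputs if $k'<k_1$. Let $W(x,y)$ be its first $D$ output bits.

Fix $X$. For each $w\in\zo^D$, fewer than $2^{k'}$ strings $y$ have $\P[W(X,y)=w]>2^{-D}+\e'$, since otherwise the uniform distribution on those strings would violate the extractor property. So for all but $2^{D+k'}$ strings $y$, the distribution of $W(X,y)$ is within $2^D\e'=\e/4$ of uniform.

It follows that $(Y,W(X,Y))$ is within $\e/4+2^{D+k'-k_2}\le\e/2$ of $Y$ together with an independent uniform seed. Applying to this pair the extractor of Theorem \ref{thm:guv}, with entropy $k_2$ and error $\e/4$, gives $\lfloor k_2/2\rfloor$ bits within $\e$ of uniform.

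\end{document}
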